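\documentclass[a4paper, 11pt]{article}

\usepackage{amsmath, amsthm, amsfonts, hyperref}
\usepackage{enumitem}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title{The heat flow conjecture for Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
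Hall and Ho conjectured that the heat flow, applied to the characteristic polynomial of a GUE matrix, carries its zeros from the semicircle law to the circular law. We prove this for real and complex Wigner matrices with finite moments, including matrices with entries $\pm1$, and we find the limiting zero distribution at every complex time. We also treat the sum of a GUE matrix and a deterministic Hermitian matrix. Along the way we prove a deterministic transport theorem for polynomials whose limiting zero distribution has a Lipschitz Cauchy transform. The main tool is the transformation of biorthogonal systems under Gaussian convolution, applied backwards in time to Lagrange interpolation polynomials.
\end{abstract}

\section{Introduction}

The zeros of a polynomial of high degree move in a complicated way when the polynomial evolves under the heat equation. For degree $N$ the natural scaling of the flow is
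\begin{equation}
 \cH_t=\exp\left(-\frac{t}{2N}\frac{d^2}{dz^2}\right),\qquad t\in\C .
\end{equation}
If all zeros are real and $t>0$, they stay real, and their large $N$ distribution is described by free convolution with a semicircle law, see \cite{Kabluchko}. For zeros that leave the real line, Hall and Ho \cite{HH} proposed a family of statements known as the \emph{heat flow conjecture}. It contains the following predictions.
\begin{enumerate}[label=(\roman*)]
\item \label{pred:i} If $p_N$ is the characteristic polynomial of a GUE matrix, then the zeros of $\cH_{-1}p_N$ fill the unit disk uniformly.
\item \label{pred:ii} If $p_N$ is the characteristic polynomial of a complex Ginibre matrix, then the zeros of $\cH_1p_N$ follow the semicircle law.
\item \label{pred:iii} If the zeros of $p_N$ have a sufficiently regular two-dimensional limit distribution with Cauchy transform $m$, then for small $t$ the zeros of $\cH_tp_N$ follow its image under $w\mapsto w+t\,m(w)$.
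\end{enumerate}
There are also versions with a deterministic matrix added, and multiplicative versions.

Hall and Ho proved an identity for the second moment of the evolved characteristic polynomial in the Gaussian models, and they verified the conjecture at the level of holomorphic moments. The predicted transport was established in \cite{HHJK} for random polynomials with independent coefficients. We recall, but could not verify, an announcement by Assiotis of results on Gaussian cases of the conjecture, so the Gaussian statements below may overlap with that work. We know of no earlier result for non-Gaussian Hermitian matrices, which are our main subject.

Prediction \ref{pred:i} differs in nature from the other two. The Hermite polynomial $\cH_1z^N$ also has semicircular zeros, but $\cH_{-1}$ maps it to $z^N$. The outcome is therefore not determined by the initial zero distribution. One has to exclude exponentially large cancellations in an oscillatory integral of $p_N$, and this has to come from the randomness of the matrix.

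\medskip

Our approach starts from an observation of Claeys, Kuijlaars and Wang \cite{CKW}. When a GUE matrix is added to a polynomial ensemble, the dual functions of a biorthogonal system are convolved with a Gaussian. The polynomials undergo the inverse transformation, which is a contour integral, and the pairing between the two families is preserved. In their study of products, the same authors regard a fixed configuration $\lambda_1,\dots,\lambda_n$ as a degenerate polynomial ensemble, whose biorthogonal system consists of the Lagrange polynomials $L_a$ and the point masses at the $\lambda_a$. We combine these two ideas and reverse the direction of time. Preservation of the pairing then reads
\begin{equation}\label{eq:key}
 \sum_{a=1}^n(\cH_{-1}L_a)(z)\,(\cH_1g)(\lambda_a)=g(z),\qquad \deg g<n .
\end{equation}
A good choice of $g$ shows that the functions $\cH_{-1}L_a$ cannot all be small. If the $\lambda_a$ are the eigenvalues of a principal minor, these functions are, up to normalization, the coefficients of $\cH_{-1}p_N(z)$ as a quadratic form in the removed column. A small ball estimate then excludes the cancellations.

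The random matrices that we consider are the following.

\begin{assumption}\label{ass:wigner}
$W=(w_{ij})$ is an $N\times N$ Hermitian matrix. The entries $w_{ij}$, $i\le j$, are independent and centered, and $\E|w_{ij}|^2=1/N$ for $i\neq j$. For every $k$ the moments $\E|\sqrt N w_{ij}|^k$ are bounded uniformly in $i,j,N$. Either all entries are real, or $\E w_{ij}^2=0$ for $i\ne j$.
\end{assumption}

We write $\sigma[p]$ for the normalized zero counting measure of a polynomial $p$. For a compactly supported probability measure $\mu$ we write
\[
 U^\mu(z)=\int\log|z-w|\,d\mu(w),\qquad m^\mu(z)=\int\frac{d\mu(w)}{z-w}.
\]
A sequence of entire functions $f_N$ is \emph{admissible} if $|f_N(z)|\le e^{CN(1+|z|)}$ for some $C$. We write $f_N\sim U$ if $f_N$ is admissible and $\frac1N\log|f_N|\to U$ in $L^1_{\rm loc}(\C)$. The limits $U$ that we need are of the following type.

\begin{assumption}\label{ass:U}
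$U:\C\to\R$ is subharmonic and $C^1$, and $m=U_x-iU_y$ is bounded and Lipschitz with constant $L>0$.
\end{assumption}

The basic example is the potential of the uniform distribution on the unit disk. There $m(w)=\bar w$ for $|w|\le1$ and $m(w)=1/w$ for $|w|\ge1$, so that $L=1$.

\section{Statement of main results}

\subsection{Wigner matrices}

For $|t|\le1$, let $\cE_t$ be the image of the uniform distribution on the unit disk under $w\mapsto w+t\bar w$. For $|t|\ge1$, let $\cE_t$ be the image of the semicircle law on $[-2,2]$ under $x\mapsto\sqrt t\,x$. The definitions agree for $|t|=1$. Thus $\cE_1$ is the semicircle law, $\cE_0$ is the circular law, and $\cE_t$ is uniform on an ellipse for $|t|<1$.

\begin{theorem}\label{thm:wigner}
Let $W$ satisfy Assumption \ref{ass:wigner} and let $p_N(z)=\det(z-W)$. Then for every $t\in\C$,
\begin{equation}
 \sigma[\cH_{t-1}p_N]\to\cE_t\qquad\text{weakly in probability as } N\to\infty.
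\end{equation}
In particular, the zeros of $\exp\left(\frac1{2N}\frac{d^2}{dz^2}\right)\det(z-W)$ obey the circular law.
\end{theorem}

Theorem \ref{thm:wigner} is proved in Section \ref{sec:proofwigner}. The entries need not have a density and need not be identically distributed.

\subsection{A deterministic transport theorem}

The next result makes no use of randomness. It settles prediction \ref{pred:iii} for Lipschitz Cauchy transforms, and it reduces Theorem \ref{thm:wigner} for $|t|\le1$ to the single time $t=0$.

\begin{theorem}\label{thm:transport}
Let $U$ satisfy Assumption \ref{ass:U}, let $|t|L\le1$, and put $T_t(w)=w+t\,m(w)$. Then,
\begin{enumerate}[label=(\alph*)]
\item $T_t$ is onto, and the formula
\begin{equation}\label{eq:Ut}
 U_t(T_t(w))=U(w)+\tfrac12\Re\left(t\,m(w)^2\right)
\end{equation}
defines a continuous function $U_t$ with $\Delta U_t=(T_t)_*\Delta U$,
\item if $f_N\sim U$, then $\cH_tf_N\sim U_t$,
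\item if $|t|L<1$ and $\cH_tf_N\sim U_t$ for an admissible sequence $f_N$, then $f_N\sim U$.
\end{enumerate}
\end{theorem}

The Hermite polynomials show that (c) fails for $|t|L=1$. Theorem \ref{thm:wigner} says that the conclusion of (c) nevertheless holds for Wigner matrices.

\begin{corollary}\label{cor:poly}
Let $\mu$ be a compactly supported probability measure such that $U^\mu$ satisfies Assumption \ref{ass:U}. Let $p_N(z)=\sum_jc_{j,N}z^j$ be monic of degree $N$, with $\sigma[p_N]\to\mu$ weakly and $\sup_N\int|w|^2d\sigma[p_N]<\infty$.
\begin{enumerate}[label=(\alph*)]
\item If $|t|L\le1$, then $\sigma[\cH_tp_N]$ converges weakly to the image of $\mu$ under $w\mapsto w+t\,m^\mu(w)$.
\item Let $L'$ be the Lipschitz constant of $w\mapsto e^wm^\mu(e^w)$. If $|t|L'\le1$, then the zero distribution of $\sum_je^{tj(N-j)/(2N)}c_{j,N}z^j$ converges weakly to the image of $\mu$ under $z\mapsto z\exp\left(t(z\,m^\mu(z)-\frac12)\right)$.
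\end{enumerate}
\end{corollary}

The proofs are given in Section \ref{sec:transport}.

\begin{rmk}
Let $X$ be the $N\times N$ corner of an infinite array of i.i.d.\ entries with mean $0$ and variance $1$, divided by $\sqrt N$. Its eigenvalue distribution tends to $\cE_0$ almost surely \cite{TV}, and its second moment is at most $\frac1N\Tr X^*X\to1$. Hence $\sigma[\cH_t\det(\cdot-X)]\to\cE_t$ almost surely for $|t|\le1$. This contains prediction \ref{pred:ii}.
\end{rmk}

\subsection{Addition of a deterministic matrix}

Let $G$ and $H$ be independent complex Ginibre and GUE matrices with entries of variance $1/N$, and put $Z_t=\sqrt{1-|t|}\,G+\sqrt t\,H$ for $|t|\le1$. Let $A$ be a deterministic $N\times N$ matrix. We assume that its norm is bounded in $N$ and that it converges in $*$-moments to an element $a$ of a tracial von Neumann algebra with trace $\tau$. Let $\mu_t$ be the Brown measure of the limit in $*$-moments of $A+Z_t$.

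\begin{theorem}\label{thm:gauss}
Suppose that $|t_0|<1$, or that $t_0=1$ and $A$ is Hermitian. Let $p_N(z)=\det(z-A-Z_{t_0})$. Then almost surely $\sigma[\cH_{t-t_0}p_N]\to\mu_t$ weakly, for all $|t|\le1$.
\end{theorem}

We prove this in Section \ref{sec:proofgauss}. The case $A=0$, $t_0=1$, $t=0$ is prediction \ref{pred:i} with almost sure convergence.

\begin{rmk}
Two variants of the conjecture are not covered here. One is a non-normal starting matrix $A+Z_{t_0}$ with $|t_0|=1$. The other concerns Brownian motions on matrix groups, for which we offer only the deterministic statement of Corollary \ref{cor:poly}(b).
\end{rmk}

\subsection*{Outline}

Section \ref{sec:transport} contains the contour estimates behind Theorem \ref{thm:transport}. In Section \ref{sec:lagrange} we use \eqref{eq:key} to bound the transformed Lagrange polynomials from below. Section \ref{sec:random} supplies the two probabilistic inputs, an eigenvalue spacing bound and a small ball estimate. Section \ref{sec:proofs} combines these results.

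\section{Transport of potentials}\label{sec:transport}

The argument of this section is an elementary instance of the method of good contours in analytic microlocal analysis \cite{Sjostrand}.

We use the following facts \cite[Theorem 4.1.9]{Hormander}. Let $f_N$ be admissible and $u_N=\frac1N\log|f_N|$. Every subsequence has a further subsequence along which $u_N$ converges, either in $L^1_{\rm loc}$ to a subharmonic function $u$, or locally uniformly to $u\equiv-\infty$. In both cases we call $u$ a \emph{limit potential}. Along this subsequence $\limsup u_N=u$ almost everywhere, and
\begin{equation}\label{eq:hartogs}
 \limsup_N\max_K(u_N-\varphi)\le\max_K(u-\varphi)
\end{equation}
for every compact set $K$ and continuous function $\varphi$.

Since $\cH_tf(z)=\E f(z+i\sqrt{t/N}\,\gamma)$ with $\gamma$ standard normal, $\cH_t$ preserves admissibility. The substitution $w\mapsto cw$ with $c\in\C\setminus\{0\}$ allows us to assume
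\begin{equation}\label{eq:normal}
 L=1,\qquad 0<t\le1
\end{equation}
in estimates for a fixed $t\neq0$. By Cauchy's theorem we then have, for any $z,w\in\C$,
\begin{align}
 \cH_tf(z)&=\sqrt{\frac N{2\pi t}}\int_\R f(w+ir)\,e^{N(w+ir-z)^2/(2t)}\,dr,\label{eq:forward}\\
 f(w)&=\sqrt{\frac N{2\pi t}}\int_\R(\cH_tf)(z+r)\,e^{-N(z+r-w)^2/(2t)}\,dr.\label{eq:backward}
\end{align}
These are the two Weierstrass transforms of \cite{CKW}, with movable lines of integration.

\subsection{Proof of Theorem \ref{thm:transport}(a)}

Since $m$ is bounded, Brouwer's theorem shows that $T_t$ is onto. If $|t|L<1$, then $T_t$ is an orientation preserving bi-Lipschitz homeomorphism.

Assume \eqref{eq:normal} and put $\phi_z(w)=U(w)+\Re\frac{(w-z)^2}{2t}$. If $T_t(w)=z$, then $\phi_z(w)$ equals the right-hand side of \eqref{eq:Ut}. Moreover
\begin{equation}\label{eq:taylor}
 \left|U(w+h)-U(w)-\Re(m(w)h)\right|\le\tfrac12|h|^2,\qquad m(w)=\frac{z-w}t,
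\end{equation}
and so for real $r$,
\begin{equation}\label{eq:saddle}
 \phi_z(w+r)\ge\phi_z(w),\qquad \phi_z(w+ir)\le\phi_z(w)-\frac{1-t}{2t}\,r^2 .
\end{equation}
Suppose that also $T_t(w')=z$. Evaluating $\phi_z$ where the horizontal line through $w$ meets the vertical line through $w'$, we find $\phi_z(w)\le\phi_z(w')$. By symmetry the two values agree, so $U_t$ is well defined.

We return to complex $t$. Solutions of $T_t(w)=z$ are locally bounded in $(t,z)$, and a limit of solutions is a solution. Hence $U_t(z)$ is jointly continuous in $(t,z)$. For $|t|L<1$, differentiation of \eqref{eq:Ut} gives $d(U_t\circ T_t)=\Re(m\,dT_t)$ almost everywhere. Thus $m_t=2\partial U_t$ equals $m\circ T_t^{-1}$, and
\[
 T_t^*(dm_t\wedge dz)=dm\wedge(dw+t\,dm)=dm\wedge dw .
\]
Since $dm\wedge dw=\frac12\Delta U\,d\bar w\wedge dw$, and likewise for $m_t$, this says that $\Delta U_t=(T_t)_*\Delta U$. The case $|t|L=1$ follows by continuity in $t$. \qed

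\medskip

If $U=U^\mu$, then \eqref{eq:Ut} gives $U_t(z)=\log|z|+o(1)$ at infinity. Hence
\begin{equation}\label{eq:potential}
 U_t=U^{(T_t)_*\mu}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:transport}(b) and (c)}

We first show that the horizontal line is a good contour in \eqref{eq:backward}.

\begin{lemma}\label{lem:reverse}
Assume \eqref{eq:normal} and let $z=T_t(w)$. Then for all real $r$,
\begin{equation}\label{eq:reverse}
 U_t(z+r)-\Re\frac{(z+r-w)^2}{2t}\le U(w)-\frac{r^2}{2t(1+t)} .
\end{equation}
\end{lemma}

\begin{proof}
Choose $w'$ with $T_t(w')=z+r$. Let $h=h_1+ih_2$ with $h_1=r/(1+t)$ and $h_2=\Im(w'-w)$, so that $w+h$ lies on the horizontal line through $w'$. By \eqref{eq:saddle} and \eqref{eq:taylor},
\begin{align*}
 U_t(z+r)&\le\phi_{z+r}(w+h)\\
 &\le U(w)+\Re\frac{(w-z-r)^2}{2t}+\frac{h_1^2+h_2^2}2+\frac{h_1^2-h_2^2-2rh_1}{2t}.
\end{align*}
The terms with $h_2$ have a non-positive sum because $t\le1$. The terms with $h_1$ add up to $-r^2/(2t(1+t))$.
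\end{proof}

\begin{lemma}\label{lem:compare}
Let $U$ satisfy Assumption \ref{ass:U}, let $|t|L\le1$, and let $f_N$ be admissible. Let $u$ and $v$ be limit potentials of $f_N$ and $\cH_tf_N$ along the same subsequence.
\begin{enumerate}[label=(\alph*)]
\item If $u\le U$, then $v\le U_t$. If in addition $|t|L<1$ and $u\ne U$, then $v\ne U_t$.
\item If $v\le U_t$, then $u\le U$. If in addition $v\ne U_t$, then $u\ne U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume \eqref{eq:normal} and fix $z=T_t(w)$. By admissibility, the part $|r|>R$ of \eqref{eq:forward} is $O(e^{N(U_t(z)-1)})$ if $R$ is large. On $|r|\le R$ we use \eqref{eq:hartogs} and \eqref{eq:saddle}. This gives
\begin{multline*}
 \limsup_N\tfrac1N\log|\cH_tf_N(z)|-U_t(z)\\
 \le\max\Big\{-1,\ \max_{|r|\le R}\Big[(u-U)(w+ir)-\frac{1-t}{2t}r^2\Big]\Big\}.
\end{multline*}
If $u\le U$, the right-hand side is non-positive. Then $v\le U_t$ almost everywhere, and hence everywhere by the sub-mean value property. If also $t<1$ and $u(w)<U(w)$, the right-hand side is negative, since an upper semicontinuous function attains its maximum. The set $\{u<U\}$ is open and $T_t$ is a homeomorphism. So if $u\neq U$, then $v<U_t$ on a set of positive measure. This proves (a).

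In the same way, \eqref{eq:backward} and \eqref{eq:reverse} give
\begin{multline*}
 \limsup_N\tfrac1N\log|f_N(w)|-U(w)\\
 \le\max\Big\{-1,\ \max_{|r|\le R}\Big[(v-U_t)(z+r)-\frac{r^2}{2t(1+t)}\Big]\Big\}.
\end{multline*}
If $v\le U_t$ this is non-positive, and it is negative on the open set $T_t^{-1}\{v<U_t\}$. That set is non-empty when $v\ne U_t$, because $T_t$ is onto. This proves (b).
\end{proof}

If $u=U$, then $v\le U_t$ by Lemma \ref{lem:compare}(a), and then $v=U_t$ by Lemma \ref{lem:compare}(b). If $v=U_t$ and $|t|L<1$, the two parts in the opposite order give $u=U$. Since this applies to every subsequence, parts (b) and (c) of Theorem \ref{thm:transport} follow. \qed

\subsection{Proof of Corollary \ref{cor:poly}}

The map $w\mapsto\log|\cdot-w|$ is continuous into $L^1_{\rm loc}$, with norm $O(\log(2+|w|))$ on each disk. The hypotheses therefore imply $p_N\sim U^\mu$. Theorem \ref{thm:transport} gives $\cH_tp_N\sim U_t$. Taking Laplacians, we get vague convergence of $\sigma[\cH_tp_N]$ to the probability measure $(T_t)_*\mu$, and hence weak convergence. This is (a).

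For (b), put $f_N(w)=e^{-Nw/2}p_N(e^w)$. Then $f_N\sim U$ with $U(w)=U^\mu(e^w)-\frac12\Re w$. Here $m(w)=e^wm^\mu(e^w)-\frac12$ is bounded and Lipschitz. The operator $\cH_t$ multiplies $e^{(j-N/2)w}$ by $e^{-tN/8}e^{tj(N-j)/(2N)}$. Now apply Theorem \ref{thm:transport} and return to the variable $z=e^w$. \qed

\section{The transformed Lagrange polynomials}\label{sec:lagrange}

Throughout this section, $\mu$ is a compactly supported probability measure such that $U=U^\mu$ satisfies Assumption \ref{ass:U} with $L=1$. We suppose that $\mu_1=(T_1)_*\mu$ is supported on $\R$.

We consider polynomials $r_N(w)=\prod_{a=1}^{N-1}(w-\lambda_a)$ with real zeros. We call a zero \emph{isolated} if it is simple and at distance at least $N^{-5}$ from the other zeros.

\begin{assumption}\label{ass:zeros}
There is a constant $C$ such that, for large $N$,
\begin{enumerate}[label=(\roman*)]
\item all zeros lie in $[-C,C]$, and $\sigma[r_N]\to\mu_1$ weakly,
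\item every interval $I$ with $|I|\ge N^{-1/2}$ contains at most $CN|I|$ zeros,
\item all but $o(N)$ zeros are isolated.
\end{enumerate}
\end{assumption}

Define
\begin{equation}\label{eq:FD}
 F_a=\cH_{-1}\left[\frac{r_N(w)}{w-\lambda_a}\right],\qquad D_N(z)=\max_{a,b}|F_a(z)-F_b(z)| .
\end{equation}
For a simple zero, $F_a=r_N'(\lambda_a)\,\cH_{-1}L_a$.

\begin{proposition}\label{prop:lagrange}
Under Assumption \ref{ass:zeros}, there are polynomials $g_N\sim U$ and numbers $\varepsilon_N\to0$ such that
\begin{equation}
 D_N(z)\ge e^{-\varepsilon_NN}|g_N(z)|\qquad\text{for all }z\in\C .
\end{equation}
\end{proposition}

\begin{proof}
We first claim that, uniformly over the isolated zeros,
\begin{equation}\label{eq:derivative}
 \tfrac1N\log|r_N'(\lambda_a)|\ge U_1(\lambda_a)-o(1).
\end{equation}
Fix $\delta>0$ and write $\log|x|=\log\max(|x|,\delta)-\log^+(\delta/|x|)$. By (i) and \eqref{eq:potential},
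\[
 \frac1N\sum_{b\ne a}\log\max(|\lambda_a-\lambda_b|,\delta)\ge U_1(\lambda_a)-o(1)
\]
uniformly in $a$. If $\lambda_a$ is isolated, then (ii) gives
\begin{align*}
 \frac1N\sum_{b\ne a}\log^+\frac\delta{|\lambda_a-\lambda_b|}
 &=\frac1N\int_{N^{-5}}^\delta\#\{b\ne a:|\lambda_a-\lambda_b|\le\rho\}\frac{d\rho}\rho\\
 &\le2C\delta+O(N^{-1/2}\log N).
\end{align*}
Letting $\delta\to0$ proves \eqref{eq:derivative}.

Next we construct $g_N$. Let $k=o(N)$ be the number of non-isolated zeros, counted with multiplicity, and let $\beta_N$ be the monic polynomial of degree $k$ with these zeros. Choose monic polynomials $b_N$ of degree $N-3-k$, with zeros in the support of $\mu$, such that $\sigma[b_N]\to\mu$. Then $b_N\sim U$.

Divisibility by $\beta_N$ amounts to $k$ linear conditions. Hence there is a non-zero polynomial $s_N$ of degree at most $k$ such that $\beta_N$ divides
\[
 q_N=\cH_1g_N,\qquad\text{where } g_N=s_Nb_N .
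\]
Normalize $s_N$ by $\max_{|w|\le1}|s_N(w)|=1$. Then $|s_N(w)|\le\max(1,|w|)^k$. Every limit potential of $s_N$ is therefore non-positive on $\C$, hence constant, and the constant is $0$ by \eqref{eq:hartogs}. It follows that $g_N\sim U$. Theorem \ref{thm:transport}(b) and \eqref{eq:hartogs} now give
\begin{equation}\label{eq:qbound}
 \tfrac1N\log|q_N|\le U_1+o(1)\qquad\text{uniformly on }[-C,C].
\end{equation}

The rational function $q_N/r_N$ has at most simple poles, all at isolated zeros, and it is $O(w^{-2})$ at infinity. Thus
\[
 q_N(w)=\sum_{a\text{ isolated}}\gamma_a\frac{r_N(w)}{w-\lambda_a},\qquad
 \gamma_a=\frac{q_N(\lambda_a)}{r_N'(\lambda_a)},\qquad\sum_a\gamma_a=0 .
\]
By \eqref{eq:derivative} and \eqref{eq:qbound} we have $\max_a|\gamma_a|\le e^{o(N)}$. Applying $\cH_{-1}$, we obtain \eqref{eq:key} in the form
\[
 g_N(z)=\sum_a\gamma_aF_a(z)=\sum_a\gamma_a\left(F_a(z)-F_1(z)\right).
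\]
Hence $|g_N(z)|\le Ne^{o(N)}D_N(z)$ for all $z$.
\end{proof}

\section{Estimates for random matrices}\label{sec:random}

In this section $X$ is one of the following matrices:
\begin{itemize}
\item $X=W$ as in Assumption \ref{ass:wigner} (the \emph{Wigner case}),
\item $X=A+H$ with $A$ Hermitian as in Theorem \ref{thm:gauss} (the \emph{Gaussian case}).
\end{itemize}
We write
\[
 X=\begin{pmatrix}X'&\xi\\ \xi^*&x_{NN}\end{pmatrix}.
\]
Let $\lambda_1\le\dots\le\lambda_{N-1}$ be the eigenvalues of $X'$, with orthonormal eigenvectors $u_a$, chosen real if $X$ is real. Let $r_N(w)=\det(w-X')$, and define $F_a$ and $D_N$ by \eqref{eq:FD}. The Schur complement formula gives
\[
 \det(w-X)=(w-x_{NN})\,r_N(w)-\sum_a|u_a^*\xi|^2\frac{r_N(w)}{w-\lambda_a}.
\]
Therefore $f_N=\cH_{-1}\det(\cdot-X)$ has the form
\begin{equation}\label{eq:quadratic}
 f_N(z)=c(z)-\sum_aF_a(z)\,|u_a^*\xi|^2,
\end{equation}
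where $c(z)$, $F_a(z)$ and $u_a$ are independent of $\xi$.

We rely on three known results.
\begin{enumerate}[label=(K\arabic*)]
\item \label{K1} \emph{Local semicircle law} \cite{EYY,BGK}. Let $\epsilon=1/20$. Under Assumption \ref{ass:wigner}, the following holds with probability $1-O(N^{-D})$ for every $D$. We have $\|W\|\le3$, every interval $I$ with $|I|\ge N^{-1/2}$ contains at most $CN|I|$ eigenvalues, and every unit eigenvector satisfies $\|u\|_\infty\le N^{-1/2+\epsilon}$. The same holds for the principal minors of sizes $N-1$ and $N-2$.
\item \label{K2} \emph{Minami bound} \cite{APSSS}. There is an absolute constant $C$ such that, for every Hermitian $A$, every interval $I$ and every $k\ge1$, the matrix $A+H$ has at least $k$ eigenvalues in $I$ with probability at most $(CN|I|)^k/k!$.
\item \label{K3} \emph{Carbery--Wright inequality} \cite{CW}. A non-zero real polynomial $Q$ of degree at most $2$ in Gaussian variables satisfies $\Prob\left(|Q|\le\delta(\E Q^2)^{1/2}\right)\le C\sqrt\delta$.
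\end{enumerate}

\subsection{Spacing of the eigenvalues}

\begin{lemma}\label{lem:spacing}
There is a constant $C$ such that $r_N$ satisfies Assumption \ref{ass:zeros}(ii) and has at most $N^{9/10}$ non-isolated zeros. This holds with probability $1-o(1)$ in the Wigner case, and almost surely for large $N$ in the Gaussian case.
\end{lemma}

\begin{proof}
In the Gaussian case the spectrum is almost surely bounded. Apply \ref{K2} to $X'$ with $k=2$ and $O(N^5)$ overlapping intervals of length $2N^{-5}$. The probability that a fixed bounded range contains a non-isolated zero is $O(N^{-3})$. Next apply \ref{K2} to intervals of length $N^{-1/2}$, with $k$ a large multiple of $\sqrt N$. The resulting probability is at most $e^{-k}$ per interval. The Borel--Cantelli lemma finishes this case.

In the Wigner case, Assumption \ref{ass:zeros}(ii) is part of \ref{K1}. For the gaps we use an interlacing argument as in \cite{NTV}. Fix $a\le N-2$ and $v=u_a$. Let $X^{(i)}$ be $X'$ with row and column $i$ removed, and let $\xi^{(i)}$ be the removed column without its diagonal entry. The $a$th eigenvalue $\kappa$ of $X^{(i)}$ lies in $[\lambda_a,\lambda_{a+1}]$. Let $u^{(i)}$ be a unit eigenvector for $\kappa$, chosen as a function of $X^{(i)}$, and let $v^{(i)}$ be $v$ without its $i$th entry. The eigenvalue equation for $v$ gives $(\lambda_a-\kappa)\,u^{(i)*}v^{(i)}=v_i\,u^{(i)*}\xi^{(i)}$, and so
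\begin{equation}\label{eq:gap}
 \lambda_{a+1}-\lambda_a\ge|v_i|\,|u^{(i)*}\xi^{(i)}| .
\end{equation}
Let $B_i$ be the event $|u^{(i)*}\xi^{(i)}|\le N^{-4}$. Conditionally on $X^{(i)}$, the real or the imaginary part of $\sqrt N\,u^{(i)*}\xi^{(i)}$ has variance at least $1/2$. The Berry--Esseen theorem and \ref{K1} then give $\Prob(B_i)=O(N^{-1/2+\epsilon})$.

If $\|v\|_\infty\le N^{-1/2+\epsilon}$, then at least $\frac34N^{1-2\epsilon}$ indices satisfy $|v_i|\ge\frac12N^{-1/2}$. If also $\lambda_{a+1}-\lambda_a<N^{-5}$, then $B_i$ occurs for all these indices by \eqref{eq:gap}. Markov's inequality gives
\[
 \Prob(\lambda_{a+1}-\lambda_a<N^{-5})=O(N^{-1/2+3\epsilon}).
\]
The expected number of non-isolated zeros is thus $O(N^{13/20})$, and the claim follows.
\end{proof}

\subsection{A small ball estimate}

\begin{lemma}\label{lem:smallball}
Uniformly in $z\in\C$, the probability that $|f_N(z)|<N^{-7}D_N(z)$ is $o(1)$ in the Wigner case and $O(N^{-3})$ in the Gaussian case.
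\end{lemma}

\begin{proof}
We condition on $X'$ and $x_{NN}$, and we may assume $D_N(z)>0$. Choose $\theta$ such that the real numbers $\alpha_a=\Re(e^{i\theta}F_a(z))$ satisfy $\max_{a,b}|\alpha_a-\alpha_b|=D_N(z)$. By \eqref{eq:quadratic},
\[
 \Re(e^{i\theta}f_N(z))=c_0-\xi^*M\xi,\qquad M=\sum_a\alpha_au_au_a^*,
\]
with a constant $c_0$. Put $M_0=M-\frac1{N-1}\Tr M$ and $\Lambda=\|M_0\|_{\HS}$. Then $\|M\|_{\HS}\ge\Lambda\ge D_N(z)/2$.

In the Gaussian case $\xi^*M\xi$ has variance at least $\|M\|_{\HS}^2/N^2$, whatever the mean of $\xi$, and \ref{K3} gives the result.

In the Wigner case the moduli $|\xi_i|$ may be deterministic, so we have to use the off-diagonal part of $M$. Let $S$ be the matrix with zero diagonal and off-diagonal entries $S_{ij}=|x'_{ij}|^2-1/N$. Assumption \ref{ass:wigner} gives
\[
 \E\Tr S^4=O(N^{-1}),\qquad \sum_i\E\Big(\sum_jS_{ij}\Big)^4=O(N^{-1}).
\]
So with probability $1-o(1)$, the norm of $S$ and all its row sums are at most $1/10$ in absolute value, and $X'$ has the properties in \ref{K1}. This event does not depend on $z$, and we assume that it occurs.

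\paragraph{Step 1: the off-diagonal part of $M$ is large and spread out.}
Let $\rho_i$ be the Euclidean norm of the $i$th row of $M_0$. Since the eigenvectors are delocalized,
\begin{equation}\label{eq:rows}
 \max_i\rho_i\le N^{-1/2+\epsilon}\Lambda,\qquad\sum_i\rho_i^2=\Lambda^2 .
\end{equation}
Write $M_0=\diag(d)+M_{\rm off}$, where $M_{\rm off}$ has zero diagonal. Because $\sum_id_i=0$,
\begin{align*}
 \|[\diag(d),X']\|_{\HS}^2&=\sum_{i\ne j}|x'_{ij}|^2(d_i-d_j)^2\\
 &=\frac{2(N-1)}N|d|^2+2\sum_id_i^2\sum_jS_{ij}-2d^TSd\ \ge\ |d|^2 .
\end{align*}
The matrix $M_0$ commutes with $X'$, so $|d|\le\|[M_{\rm off},X']\|_{\HS}\le6\|M_{\rm off}\|_{\HS}$. Hence $\|M_{\rm off}\|_{\HS}^2\ge\Lambda^2/37$. Averaging over all partitions of the index set into two parts, we find a partition $I\cup J$ whose off-diagonal block satisfies
\begin{equation}\label{eq:block}
 \|M_{IJ}\|_{\HS}^2\ge\tfrac14\|M_{\rm off}\|_{\HS}^2\ge\Lambda^2/148 .
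\end{equation}

\paragraph{Step 2: decoupling.}
We follow \cite{CTV}. Write $\sqrt N\xi=(x,y)$ according to $I\cup J$, and let $(x',y')$ be an independent copy. Put $Q(x,y)=N(c_0-\xi^*M\xi)$ and $\delta=N^{-1/10}$. Let $P$ be the probability that $|Q(x,y)|\le\delta\Lambda$. By two applications of the Cauchy--Schwarz inequality, this bound holds simultaneously at $(x,y)$, $(x',y)$, $(x,y')$ and $(x',y')$ with probability at least $P^4$. Taking the alternating sum of the four values gives
\[
 P^4\le\Prob(|B|\le4\delta\Lambda),\qquad B=2\Re\left((x-x')^*M_{IJ}(y-y')\right).
\]

\paragraph{Step 3: comparison with Gaussian variables.}
We use Lindeberg's method as in \cite{MOO}. Replace the coordinates of $x-x'$ and $y-y'$ one at a time by centered Gaussian vectors in $\R^2$ with the same covariance. Call the final form $\widetilde B$. At each stage the form is real-affine in the coordinate $i$ that is being replaced. By Rosenthal's inequality, the part that depends on this coordinate has third absolute moment $O(\rho_i^3)$.

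Take a smooth function with values in $[0,1]$ that equals $1$ on $[-4\delta\Lambda,4\delta\Lambda]$, vanishes outside $[-8\delta\Lambda,8\delta\Lambda]$, and has third derivative $O((\delta\Lambda)^{-3})$. Taylor's formula and \eqref{eq:rows} give
\begin{align*}
 \Prob(|B|\le4\delta\Lambda)&\le\Prob(|\widetilde B|\le8\delta\Lambda)+C(\delta\Lambda)^{-3}\sum_i\rho_i^3\\
 &\le\Prob(|\widetilde B|\le8\delta\Lambda)+C\delta^{-3}N^{-1/2+\epsilon}.
\end{align*}
Both for real entries and for entries with $\E w_{ij}^2=0$, we have $\E\widetilde B^2\ge8\|M_{IJ}\|_{\HS}^2$. By \eqref{eq:block} and \ref{K3},
\[
 P^4=O\left(\sqrt\delta+\delta^{-3}N^{-1/2+\epsilon}\right)=O(N^{-1/20}).
\]
Finally $\delta\Lambda/N\ge N^{-7}D_N(z)$, and the lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:wigner} and \ref{thm:gauss}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:wigner}}\label{sec:proofwigner}

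Let $U=U^{\cE_0}$, so that $L=1$ and $U_t=U^{\cE_t}$ for $|t|\le1$. Let $f_N=\cH_{-1}p_N$. By Lemma \ref{lem:smallball} and Fubini's theorem, the area of
\begin{equation}\label{eq:badset}
 \{z:\ |z|\le R,\ |f_N(z)|<N^{-7}D_N(z)\}
\end{equation}
tends to $0$ in probability for each $R$.

It suffices to show that every subsequence has a further subsequence along which the conclusion holds almost surely. By Wigner's theorem, \ref{K1} and Lemma \ref{lem:spacing}, we can choose this subsequence so that almost surely
\begin{itemize}
\item $p_N\sim U_1$,
\item $r_N$ satisfies Assumption \ref{ass:zeros} with $\mu_1=\cE_1$,
\item the area of \eqref{eq:badset} tends to $0$ for every $R$.
\end{itemize}
Fix a realization with these three properties.

\paragraph{Time $t=0$.}
Let $u$ be a limit potential of $f_N$. Since $\cH_1f_N=p_N\sim U_1$, Lemma \ref{lem:compare}(b) gives $u\le U$. On the other hand, Proposition \ref{prop:lagrange} gives polynomials $g_N\sim U$ such that
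\[
 \tfrac1N\log|f_N(z)|\ge\tfrac1N\log|g_N(z)|-o(1)
\]
on $|z|\le R$, outside the set \eqref{eq:badset}. Hence $u\ge U$ almost everywhere. We conclude that $f_N\sim U$.

\paragraph{Times $|t|\le1$.}
By Theorem \ref{thm:transport}(b), $\cH_{t-1}p_N=\cH_tf_N\sim U^{\cE_t}$. Taking Laplacians gives $\sigma[\cH_{t-1}p_N]\to\cE_t$.

\paragraph{Times $|t|>1$.}
Let $V$ be the potential of the uniform distribution on the disk of radius $\sqrt{|t|}$. It satisfies Assumption \ref{ass:U} with $L=1/|t|$, and we have $V\ge U$ and $V_t=U^{\cE_t}$. By Lemma \ref{lem:compare}(a), every limit potential $v$ of $\cH_tf_N$ satisfies $v\le V_t$.

The polynomial $\cH_tf_N$ is monic of degree $N$. The mean of $\frac1N\log|\cH_tf_N|$ over the circle $|z|=\rho$ is therefore at least $\log\rho$. For large $\rho$ the mean of $V_t$ equals $\log\rho$, so $v=V_t$ almost everywhere on a large annulus. The function $v-V_t$ is subharmonic and non-positive on the connected set $\C\setminus\sqrt t\,[-2,2]$. By the maximum principle it vanishes there. Thus $\cH_tf_N\sim U^{\cE_t}$ in this case as well. \q\subsection{Proof of Theorem \ref{thm:gauss}}\label{sec:proofgauss}

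We use the description of the Brown measures $\mu_t$ from \cite{Zhong,BYZ}. The potential $U=U^{\mu_0}$ is given by
\begin{equation}\label{eq:brown}
 2U(w)=\sup_{\varepsilon>0}\left\{\tau\log\left((w-a)^*(w-a)+\varepsilon\right)-\varepsilon\right\},
\end{equation}
and for $|t|\le1$ the measure $\mu_t$ is the image of $\mu_0$ under $w\mapsto w+t\,m^{\mu_0}(w)$.

We check that $U$ satisfies Assumption \ref{ass:U} with $L=1$. Substituting $y=|w|^2+\varepsilon$ in \eqref{eq:brown} gives
\[
 2U(w)-|w|^2=\sup_{y>|w|^2}\left\{\tau\log(y-\bar wa-wa^*+a^*a)-y\right\}.
\]
The expression in braces is jointly concave in $(w,y)$ on a convex set, so the supremum is concave in $w$. Thus the distributional Hessian of $U$ is at most the identity. Its trace is non-negative, so it is also at least minus the identity. Hence $U$ is $C^1$ and $m$ is $1$-Lipschitz. Since $m$ tends to $0$ at infinity, it is bounded. By \eqref{eq:potential}, $U_t=U^{\mu_t}$.

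Put $f_N=\cH_{-t_0}p_N$. By Theorem \ref{thm:transport}(b) it suffices to show that $f_N\sim U$ almost surely.

If $|t_0|<1$, then $A+Z_{t_0}$ is the sum of a matrix that converges almost surely in $*$-moments and an independent non-zero multiple of a Ginibre matrix. By \'Sniady's theorem \cite{Sniady}, the eigenvalue distribution of such a sum converges almost surely to the Brown measure of its limit, here $\mu_{t_0}$. The norms are almost surely bounded, so $p_N\sim U_{t_0}$. Theorem \ref{thm:transport}(c) gives $f_N\sim U$.

If $t_0=1$ and $A$ is Hermitian, then $\mu_1$ is supported on $\R$. It is the almost sure limit of the eigenvalue distribution of $A+H$ \cite{Pastur}, and by interlacing also of that of $X'$. By Lemma \ref{lem:spacing}, Assumption \ref{ass:zeros} holds almost surely. By Lemma \ref{lem:smallball}, the expected area of \eqref{eq:badset} is $O(N^{-3})$, so this area tends to $0$ almost surely. The three properties listed in Section \ref{sec:proofwigner} therefore hold almost surely along the full sequence, with $\mu_1$ in place of $\cE_1$. The argument given there for $t=0$ yields $f_N\sim U$. \qed

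\begin{thebibliography}{99}

\bibitem{APSSS} M.~Aizenman, R.~Peled, J.~Schenker, M.~Shamis and S.~Sodin, Matrix regularizing effects of Gaussian perturbations, \emph{Commun. Contemp. Math.} 19 (2017).

\bibitem{BYZ} S.~Belinschi, Z.~Yin and P.~Zhong, The Brown measure of a sum of two free random variables, one of which is triangular elliptic, \emph{Adv. Math.} 441 (2024).

\bibitem{BGK} F.~Benaych-Georges and A.~Knowles, Lectures on the local semicircle law for Wigner matrices, arXiv:1601.04055.

\bibitem{CW} A.~Carbery and J.~Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$, \emph{Math. Res. Lett.} 8 (2001), 233--248.

\bibitem{CKW} T.~Claeys, A.~B.~J.~Kuijlaars and D.~Wang, Correlation kernels for sums and products of random matrices, \emph{Random Matrices Theory Appl.} 4 (2015).

\bibitem{CTV} K.~Costello, T.~Tao and V.~Vu, Random symmetric matrices are almost surely nonsingular, \emph{Duke Math. J.} 135 (2006), 395--413.

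\bibitem{EYY} L.~Erd\H{o}s, H.-T.~Yau and J.~Yin, Rigidity of eigenvalues of generalized Wigner matrices, \emph{Adv. Math.} 229 (2012), 1435--1515.

\bibitem{HH} B.~C.~Hall and C.-W.~Ho, The heat flow conjecture for polynomials and random matrices, arXiv:2202.09660.

\bibitem{HHJK} B.~C.~Hall, C.-W.~Ho, J.~Jalowy and Z.~Kabluchko, Zeros of random polynomials undergoing the heat flow, arXiv:2308.11685.

\bibitem{Hormander} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, Berlin, 1983.

\bibitem{Kabluchko} Z.~Kabluchko, Lee--Yang zeroes of the Curie--Weiss ferromagnet, unitary Hermite polynomials, and the backward heat flow, arXiv:2203.05533.

\bibitem{MOO} E.~Mossel, R.~O'Donnell and K.~Oleszkiewicz, Noise stability of functions with low influences: invariance and optimality, \emph{Ann. of Math.} 171 (2010), 295--341.

\bibitem{NTV} H.~Nguyen, T.~Tao and V.~Vu, Random matrices: tail bounds for gaps between eigenvalues, \emph{Probab. Theory Related Fields} 167 (2017), 777--816.

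\bibitem{Pastur} L.~A.~Pastur, On the spectrum of random matrices, \emph{Theoret. and Math. Phys.} 10 (1972), 67--74.

\bibitem{Sjostrand} J.~Sj\"ostrand, Singularit\'es analytiques microlocales, \emph{Ast\'erisque} 95 (1982).

\bibitem{Sniady} P.~\'Sniady, Random regularization of Brown spectral measure, \emph{J. Funct. Anal.} 193 (2002), 291--313.

\bibitem{TV} T.~Tao and V.~Vu, Random matrices: universality of ESDs and the circular law (with an appendix by M.~Krishnapur), \emph{Ann. Probab.} 38 (2010), 2023--2065.

\bibitem{Zhong} P.~Zhong, Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra, arXiv:2108.09844.

\end{thebibliography}

\end{document}
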